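\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}[lemma]{Example}
\newtheorem{theorem}{Theorem}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\proofend}{$\Box$\bigskip}
\def\proof{\paragraph{Proof.}}

\begin{document}

\title{Outer length billiards at infinity:\\ sharp estimates and escaping orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The outer length billiard acts on the exterior of a plane convex table $K$. Its orbits are the broken lines of extremal length circumscribed about $K$. It was introduced in \cite{AT} and studied in \cite{BBF,BBS,BT}.

The map $F$ is constructed as follows. Given a point $x$, follow the support line through $x$ that has $K$ on its left, and let $q$ be the contact point. Draw the circle that touches this line at $q$ from the right and also touches the other support line through $x$. The third common tangent of this circle and $K$ meets the line $xq$ at $F(x)$. The map is undefined when the line $xq$ contains a segment of $\partial K$.

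Let $(\alpha,r)$ be polar coordinates centered inside $K$, and let $w(\alpha)$ be the distance between the support lines of direction $\alpha$. Denote by $\Phi$ the time-one map of the field
$$
X=-\frac{2w(\alpha)}{r}\,\frac{\partial}{\partial\alpha}.
$$
Albers, Edwards-Costa and Tabachnikov \cite[Theorem 2]{AET} proved that if $\partial K$ is smooth and positively curved, then
\begin{equation}\label{eq:AET}
|F^2(x)-\Phi(x)|\le \frac{C_K}{|x|}.
\end{equation}
They also showed that all orbits are bounded when such a table is sufficiently smooth. For polygons, Edwards-Costa \cite{EC} proved that a distant orbit stays in an annulus of bounded width during one revolution, and he expected this to hold for all convex tables. On the basis of experiments, he conjectured that the square has an open set of diverging orbits \cite[Conjecture 5.4]{EC}.

Our first aim is to find the sharp form of (\ref{eq:AET}). Theorem \ref{thm:univ} gives a formula for $F^2$ that is valid for every convex table, with an absolute constant in the error term. Theorem \ref{thm:sharp} determines exactly which tables satisfy (\ref{eq:AET}) and for which ones the error is $o(1/|x|)$. It also gives the leading term of the error for $C^2$ ovals. Theorem \ref{thm:long} shows that, for every table, the flow follows the orbit within a bounded distance for any fixed number of revolutions, and that no orbit grows faster than a multiple of $\sqrt n$.

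Our second aim is to show that orbits do escape. By Theorem \ref{thm:rect}, every rectangle has an orbit that grows like $\sqrt n$, and the square has an open set of them. This proves the conjecture of Edwards-Costa. By Theorem \ref{thm:gen}, a generic $C^2$ oval of positive curvature has an escaping orbit, although it satisfies (\ref{eq:AET}). To our knowledge, no unbounded orbit of an outer length billiard was previously proved to exist.

For the outer area billiard, the existence of unbounded orbits is the Moser--Neumann question. Schwartz \cite{Sc} found them for a kite, Dolgopyat and Fayad \cite{DF} for the half-disc, and recently Sorrentino \cite{So} for $C^1$-generic centrally symmetric strictly convex tables, whose curvature measures are singular. Theorem \ref{thm:gen} covers this system too, and it provides examples of class $C^2$ with positive curvature.

We do not decide whether every polygon has an unbounded orbit, nor how much smoothness beyond $C^2$ forces boundedness.

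\section{Tangent segments and the generating function}\label{sect:prelim}

A {\it table} is any compact convex set $K$ with the origin in its interior. Let $D$ be its diameter and $P$ its perimeter. Put $e(\theta)=(\cos\theta,\sin\theta)$. Let $L(\theta)$ be the support line of direction $e(\theta)$ with $K$ on its left, and let $h(\theta)$ be its distance from the origin. Thus $h$ is the support function with a shifted argument, and it is $D$-Lipschitz. Set
$$
w(\theta)=h(\theta+\pi)+h(\theta),\quad v(\theta)=h(\theta+\pi)-h(\theta),\quad \mu=h+h'',\quad \nu=w+w''.
$$
Here $\mu$ and $\nu$ are positive measures. The measure $\mu$ is the length of $\partial K$, distributed according to the tangent direction, and $\nu$ is $\pi$-periodic with mass $P$ per period. The contact point $q(\theta)$ satisfies $q\cdot e=h'$ and $dq=e\,d\mu$.

We write an orbit as $x_n=L_n\cap L_{n+1}$, where $L_n=L(\theta_n)$ touches $K$ at $q_n$ and
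$$
\theta_{n+1}=\theta_n+\pi-\delta_n,\qquad 0<\delta_n<\pi.
$$
So $\delta_n$ is the angle under which $K$ is seen from $x_n$. The numbers $\phi_n=\theta_n-n\pi$ decrease by $\delta_n$ at each step. All statements refer to points at which the iterates involved are defined. On the first and last lines of a finite orbit, any contact point may be chosen. Let
$$
A_n=|x_nq_n|,\qquad B_n=|x_nq_{n+1}|,\qquad H_n=A_n+B_n.
$$
Computing the radius of the auxiliary circle in two ways gives the reflection law
\begin{equation}\label{eq:law}
B_{n-1}\cot\frac{\delta_{n-1}}2=A_n\cot\frac{\delta_n}2.
\end{equation}

The first identity of the next lemma is used in \cite{AET,EC}. The second shows that $H_n$ is almost conserved.

\begin{lemma}\label{lm:H}
Let $|x_{n-1}|>2D$ or $|x_n|>2D$. Then $L_{n-1},L_n,L_{n+1}$ bound a triangle $x_{n-1}x_nz_n$ containing $K$. With $a_n=|z_nq_{n-1}|$ and $b_n=|z_nq_{n+1}|$, one has
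\begin{gather}
|x_{n-1}q_n|+|x_{n-1}z_n|=|x_nq_n|+|x_nz_n|,\label{eq:ell}\\
H_n-H_{n-1}=a_n-b_n,\qquad |H_n-H_{n-1}|\le|q_{n-1}q_{n+1}|.\label{eq:H}
\end{gather}
\end{lemma}

\proof
By symmetry, assume that $|x_{n-1}|>2D$. Both tangent segments from $x_{n-1}$ are longer than $D$. Hence $\delta_{n-1}<\pi/3$, and the left side of (\ref{eq:law}) exceeds $D$. If $\delta_n\ge\pi/2$, then $A_n\le D$ and the right side is at most $D$, which is impossible. So $\delta_{n-1}+\delta_n<\pi$, and the triangle exists.

The auxiliary circle is the excircle opposite to $z_n$. The two sides of (\ref{eq:ell}) are the lengths of the two tangents to it from $z_n$. Substituting $|x_{n-1}z_n|=A_{n-1}+a_n$ and $|x_nz_n|=B_n+b_n$ gives (\ref{eq:H}).
\proofend

Since $|H_n-2|x_n||\le2D$, it follows that at every step of every orbit
\begin{equation}\label{eq:step}
\big||x_n|-|x_{n-1}|\big|\le3D.
\end{equation}

In Section \ref{sect:gen} we need the generating function, in the form found in \cite{BBS,BT}. Let $h\in C^2$ and $h+h''>0$. For the point $L(\theta)\cap L(\psi)$, where $\psi=\theta+\pi-\delta$, one has
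$$
A=\frac{h(\psi)+h(\theta)\cos\delta}{\sin\delta}-h'(\theta),\qquad B=\frac{h(\theta)+h(\psi)\cos\delta}{\sin\delta}+h'(\psi).
$$
Therefore the function $S(\theta,\psi)=(h(\theta)+h(\psi))\cot(\delta/2)$ has the partial derivatives
$$
S_1=-A\cot\frac\delta2-h(\theta),\qquad S_2=B\cot\frac\delta2+h(\psi),\qquad S_{12}=-\frac{A+B}{2\sin^2(\delta/2)}<0,
$$
and (\ref{eq:law}) becomes
\begin{equation}\label{eq:EL}
S_2(\theta_{n-1},\theta_n)+S_1(\theta_n,\theta_{n+1})=0.
\end{equation}
In the coordinates $(\theta,A\cot(\delta/2))$, the map $F$ is an area preserving $C^1$ twist diffeomorphism of $S^1\times(0,\infty)$ that fixes both ends.

\section{The second iteration at infinity}\label{sect:inf}

Let $x=x_0$ have polar coordinates $(\alpha,r)$.

\begin{theorem}\label{thm:univ}
There is an absolute constant $C$ such that, for every table and for $r\ge CD$,
$$
\big|F^2(x)-\Phi(x)-(a_2-b_1)\,e(\alpha)\big|\le\frac{CD^2}{r},\qquad
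|a_2-b_1|\le\nu\Big(\Big[\alpha-\frac{CD}r,\ \alpha+\frac{CD}r\Big]\Big).
$$
\end{theorem}

In particular, if the radius of curvature is at most $\rho$, then (\ref{eq:AET}) holds for $r\ge CD$ with $C_K$ an absolute multiple of $D\rho$. This condition is sufficient, but the exact one is weaker. Recall that a continuous periodic function $f$ belongs to the {\it Zygmund class} $\Lambda_*$ if
$$
f(\theta+t)-2f(\theta)+f(\theta-t)=O(t)
$$
uniformly in $\theta$. It belongs to $\lambda_*$ if the same holds with $o(t)$.

\begin{theorem}\label{thm:sharp}
Let $K$ be any table, and let $r\to\infty$.
\begin{enumerate}
\item[(i)] $F^2(x)-\Phi(x)=O(1/r)$ if and only if $v'$ is Lipschitz and $w'\in\Lambda_*$.
\item[(ii)] $F^2(x)-\Phi(x)=o(1/r)$ if and only if $K=-K$ and $w'\in\lambda_*$.
\item[(iii)] If $h\in C^2$ then, uniformly in $\alpha$,
$$
r\,\big(F^2(x)-\Phi(x)\big)\to w(\alpha)v''(\alpha)\,e(\alpha)+w'(\alpha)v(\alpha)\,e(\alpha+\pi/2).
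$$
\end{enumerate}
\end{theorem}

Here is the plan. The polar angle of $F^2(x)$ depends only on the positions of the support lines, so the flow always predicts it correctly. The radius is read off from (\ref{eq:ell}). Its increment is a finite difference of $h'$, and Theorem \ref{thm:sharp} amounts to recognizing when this difference is small.

Write $r_k=|x_k|$ and $h_k=h(\theta_k)$. Let $\alpha_k$ be the polar angle of $(-1)^kx_k$, with $\alpha_0=\alpha$.

\begin{lemma}\label{lm:exp}
For $r/D$ large, and with absolute implied constants, one has
\begin{align}
\delta_k&=w(\alpha)/r+O(D^2/r^2),\quad k=0,1,2,\label{eq:delta}\\
\alpha_0-\alpha_2&=h_1(1/r_0+1/r_1)+h_2(1/r_1+1/r_2)+O(D^3/r^3),\label{eq:ang}\\
r_n-r_{n-1}&=e(\theta_n)\cdot(q_n+z_n)+O(D^3/r^2),\quad n=1,2,\label{eq:r1}\\
r_2-r_0&=a_2-b_1-\delta_1v(\alpha)+O(D^3/r^2).\label{eq:r2}
\end{align}
\end{lemma}

\proof
Since $x_k$ lies on $L_k$ and on $L_{k+1}$,
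\begin{equation}\label{eq:arcsin}
\alpha_k=\phi_k-\arcsin(h_k/r_k)=\phi_{k+1}+\arcsin(h_{k+1}/r_k).
\end{equation}
By (\ref{eq:step}), $r_k=r+O(D)$, so all the $\alpha_k$ and $\phi_k$ involved equal $\alpha+O(D/r)$. This gives (\ref{eq:ang}) and, since $h$ is $D$-Lipschitz, (\ref{eq:delta}).

The angle at $z_n$ is obtuse. Hence $a_n,b_n\le|q_{n-1}q_{n+1}|\le D$ and $|z_n|\le2D$. For $|y|\le2D$,
$$
|x_k-y|=r_k-(-1)^ke(\alpha_k)\cdot y+\frac{\det(e(\alpha),y)^2}{2r}+O(D^3/r^2).
$$
Substitute this in (\ref{eq:ell}). The quadratic terms cancel. By (\ref{eq:arcsin}), $e(\alpha_{n-1})+e(\alpha_n)=2e(\phi_n)+O(D^2/r^2)$, and (\ref{eq:r1}) follows.

Now add the two equations (\ref{eq:r1}), using $z_1=q_2+b_1e(\theta_2)$ and $z_2=q_1-a_2e(\theta_1)$:
$$
r_2-r_0=(e(\theta_1)+e(\theta_2))\cdot(q_1+q_2)+(a_2-b_1)\cos\delta_1+O(D^3/r^2).
$$
Here $e(\theta_1)+e(\theta_2)=-\delta_1e(\alpha+\pi/2)+O(D^2/r^2)$, and
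$$
e(\alpha+\pi/2)\cdot(q_1+q_2)=h_1-h_2+O(D^2/r)=v(\alpha)+O(D^2/r).
$$
This proves (\ref{eq:r2}).
\proofend

\paragraph{Proof of Theorem \ref{thm:univ}.}
Let $\alpha_\Phi$ be the polar angle of $\Phi(x)$. Both $\alpha_\Phi$ and, by (\ref{eq:ang}), $\alpha_2$ equal $\alpha-2w(\alpha)/r+O(D^2/r^2)$. The first estimate now follows from (\ref{eq:r2}) and the identity
\begin{equation}\label{eq:split}
F^2(x)-\Phi(x)=(r_2-r_0)\,e(\alpha_2)+r\,(e(\alpha_2)-e(\alpha_\Phi)).
\end{equation}
For the second, $a_2\le|q_1q_3|$ and $b_1\le|q_0q_2|$. These chords subtend boundary arcs whose tangent directions are within $O(D/r)$ of $\alpha+\pi$ and of $\alpha$, respectively.
\proofend

From now on, the implied constants may depend on $K$. Consider the operators
$$
T_\delta f(\phi)=f(\phi-\delta),\qquad M_\delta f(\phi)=\frac1{2\delta}\int_{\phi-\delta}^{\phi+\delta}f.
$$

\begin{lemma}\label{lm:rad}
With $\phi=\phi_1$ and $\delta=\delta_1$, one has
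$$
2(r_2-r_0)=(1+T_\delta)(1-M_\delta)w'(\phi)+(1-T_\delta)(1+M_\delta)v'(\phi)+O(\delta).
$$
If $h\in C^1$, then the error term is $o(\delta)$, and $\alpha_2-\alpha_\Phi=w'(\alpha)v(\alpha)/r^2+o(r^{-2})$.
\end{lemma}

\proof
The vector $q_{n-1}-q_{n+1}=a_ne(\theta_{n-1})+b_ne(\theta_{n+1})$ is the integral of $e\,d\mu$ over an arc of directions of length $\eps_n=\delta_{n-1}+\delta_n$. Hence
$$
a_2=\int_0^{\eps_2}\frac{\sin(\eps_2-t)}{\sin\eps_2}\,d\mu(\theta_1-t),\qquad
b_1=\int_0^{\eps_1}\frac{\sin(\eps_1-t)}{\sin\eps_1}\,d\mu(\theta_2+t).
$$
By (\ref{eq:delta}), $\eps_1$ and $\eps_2$ equal $2\delta+O(\delta^2)$. So we may replace both kernels by $\max(1-t/2\delta,0)$ at the cost of $O(\delta)\,\nu([\phi-3\delta,\phi+3\delta])$. This is $O(\delta)$, and it is $o(\delta)$ if $h\in C^1$, since then $\nu$ has no atoms. Up to such errors, integration by parts gives
$$
a_2=(1-T_\delta M_\delta)h'(\phi+\pi)+\delta h(\phi+\pi),\qquad b_1=(M_\delta-T_\delta)h'(\phi)+\delta h(\phi).
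$$
Substituting in (\ref{eq:r2}), with $h(\cdot+\pi)=(w+v)/2$ and $h=(w-v)/2$, gives the first formula.

Let $h\in C^1$. Then $a_2,b_1=o(1)$, so $r_2=r+o(1)$ and, by (\ref{eq:r1}), $r_1=r+v'+o(1)$. Here and below the functions are evaluated at $\alpha$. Up to $O(r^{-2})$, one has $\phi_1=\alpha-(w+v)/2r$ and $\phi_2=\phi_1-w/r$. Therefore
$$
h_1+h_2=w-\frac{2ww'+vw'-wv'}{2r}+o(1/r),
$$
and (\ref{eq:ang}) yields
$$
\alpha_2=\alpha-\frac{2w}r+\frac{2ww'+vw'}{r^2}+o(r^{-2}).
$$
On the other hand, $\alpha_\Phi=\alpha-2w/r+2ww'/r^2+o(r^{-2})$.
\proofend

The next lemma is a variant of the Littlewood--Paley description of the Zygmund classes.

\begin{lemma}\label{lm:zyg}
Let $f$ be a bounded $2\pi$-periodic function. Then $\|(1+T_\delta)(1-M_\delta)f\|_\infty$ is $O(\delta)$, respectively $o(\delta)$, if and only if $f$ agrees almost everywhere with a function in $\Lambda_*$, respectively $\lambda_*$.
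\end{lemma}

\proof
Sufficiency holds because $2(M_\delta-1)f$ is the average of the second differences of $f$ with steps $t\in[0,\delta]$.

For the converse, note that the operator multiplies $e^{ik\phi}$ by $m(k\delta)$, where
$$
m(\xi)=(1+e^{-i\xi})\Big(1-\frac{\sin\xi}\xi\Big).
$$
This function has no zeros in $1/2\le|\xi|\le2$. Choose a smooth $\chi$ supported in this set with $\sum_{j\ge0}\chi(2^{-j}\xi)=1$ for $|\xi|\ge1$, and put $f_j=\sum_k\chi(2^{-j}k)\hat f(k)e^{ik\phi}$. Both $\chi/m$ and $\xi^2\chi/m$ are Fourier transforms of integrable functions. So the hypothesis with $\delta=2^{-j}$ gives
$$
\|f_j\|_\infty\le c_j2^{-j},\qquad \|f_j''\|_\infty\le c_j2^j,
$$
where $c_j$ is bounded, respectively tends to zero. Hence $f=\hat f(0)+\sum f_j$ is continuous. Its second difference with step $t$ is at most $\sum c_j\min(4\cdot2^{-j},t^22^j)$, which is $O(t)$, respectively $o(t)$.
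\proofend

\paragraph{Proof of Theorem \ref{thm:sharp}.}
The last term of (\ref{eq:split}) is always $O(1/r)$, so (i) is a question about $r_2-r_0$. The pair $(\phi,\delta)$ determines $x_1$, and $\delta$ is comparable with $1/r$. For each small $\delta$, all but countably many $\phi$ occur.

In Lemma \ref{lm:rad}, the term containing $w'$ is invariant under $\phi\mapsto\phi+\pi$, while the term containing $v'$ changes sign. So their sum is uniformly $O(\delta)$ if and only if each of them is. Lemma \ref{lm:zyg} deals with the first term. The second, divided by $\delta$, tends to $2v''$ as a distribution. So it is $O(\delta)$ only if $v'$ is Lipschitz, and the converse is clear. This proves (i).

By (i), either side of the equivalence in (ii) implies $h\in C^1$. So the same argument applies with $o(\delta)$. It shows that $r_2-r_0=o(1/r)$ if and only if $w'\in\lambda_*$ and $v''=0$. The latter means that $v=0$, that is, $K=-K$. In this case $\alpha_2-\alpha_\Phi=o(r^{-2})$ by Lemma \ref{lm:rad}, which proves (ii).

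If $h\in C^2$, then Lemma \ref{lm:rad} gives $r_2-r_0=\delta v''(\alpha)+o(\delta)$. Now (iii) follows from (\ref{eq:delta}) and (\ref{eq:split}).
\proofend

\begin{example}
{\rm Let $K$ be the unit disc of the $L_p$-norm, $1<p<\infty$. If $p\le2$, then $h\in C^2$ and $K=-K$, so the error is $o(1/r)$. If $p>2$, then $w'$ behaves like ${\rm sign}(\theta)|\theta|^{1/(p-1)}$ near zero, and (\ref{eq:AET}) fails. In particular, it fails for the strictly convex analytic curve $x^4+y^4=1$. It also fails whenever $\partial K$ contains a segment.}
\end{example}

\subsection{Many iterations}

Even when (\ref{eq:AET}) fails, the errors accumulated during a revolution are as small as (\ref{eq:AET}) would make them. Put $W=\int_0^\pi d\alpha/w(\alpha)$.

\begin{theorem}\label{thm:long}
Let $K$ be any table.
\begin{enumerate}
\item[(i)] For every $T>0$ there is $C$ such that $|F^{2n}(x)-\Phi^n(x)|\le C$ for $|x|\ge C$ and $0\le n\le T|x|$.
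\item[(ii)] Every infinite orbit satisfies $\limsup_{n\to\infty}|F^n(x)|^2/n\le P/W$.
\end{enumerate}
\end{theorem}

\proof
The boundary arcs from $q_{i+1}$ to $q_{i-1}$ follow one another for even $i$, and likewise for odd $i$. So, as long as the orbit stays outside the disc of radius $2D$, (\ref{eq:H}) gives
\begin{equation}\label{eq:var}
|H_n-H_0|\le\nu([\phi_{n+1},\phi_0]).
\end{equation}
Let $s(\phi)=\int_\phi^0d\psi/w(\psi)$ and $s_n=s(\phi_n)$. By (\ref{eq:delta}),
\begin{equation}\label{eq:s}
s_{n+1}-s_n=|x_n|^{-1}+O(|x_n|^{-2}).
\end{equation}

Let $r=|x_0|$ be large and $n\le2Tr$. If $|x_i|\ge r/2$ for $i<n$, then $\phi_0-\phi_{n+1}=O(1)$, and (\ref{eq:var}) gives $|x_n|=r+O(1)$. By induction this holds for all such $n$. Hence $s_n-s_0=n/r+O(1/r)$. Also $\alpha_n=\phi_n+O(1/r)$. The flow of $X$ preserves $r$ and increases $s(\alpha)$ at the rate $2/r$. This proves (i).

For (ii), start at a distant point $x_0$, and let $n$ be the last index with $\phi_0-\phi_{n+1}<\pi$. Call this part of the orbit a block. By (\ref{eq:var}) and (\ref{eq:s}), $H$ stays within $P$ of $H_0$ in the block, and $n=WH_0/2+O(1)$. Thus, given $\eps>0$, there is a disc such that a block starting outside it raises $H^2$ by at most $4P/W+\eps$ per step on average. Cut the orbit into blocks, starting after its last visit to this disc before time $n$. The final incomplete block changes $H$ by at most $P$, so $H_n\le\sqrt{(4P/W+\eps)n}+O(1)$.
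\proofend

\section{Escaping orbits for rectangles}\label{sect:rect}

The order of growth in Theorem \ref{thm:long} is attained. Let $t_*\approx2.87$ be the root of
$$
\int_0^{\pi/2}\frac{d\phi}{t^{-1}\cos\phi+\sin\phi}=2.
$$

\begin{theorem}\label{thm:rect}
For every rectangle there are a constant $C>0$ and a point $x$ such that $|F^n(x)|\sim C\sqrt n$ as $n\to\infty$. If the ratio of the long side to the short one is less than $t_*$, then an open set of points has this property. For the square of side $\ell$, one can take $C=\ell/(\sqrt3\ln(1+\sqrt2))$.
\end{theorem}

The quantity $H_n$ changes only when the lines $L_n$ turn past the direction of a side. We show that the passage from one such event to the next is close to a piecewise linear map. Then we find accelerating orbits of that map and prove that they persist. This strategy comes from \cite{DF} and from the work of De Simoi and Dolgopyat on Fermi--Ulam models \cite{DD}.

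Let the sides be parallel to the axes, with lengths $\ell_0\le\ell_1$, and let $d$ be the length of the diagonal. We begin with an elementary integral. Consider a triangle with base $b$, base angles $\beta,\beta'$, and sum of lateral sides $H$. Integrate the reciprocal width of the base over the directions that lie inside the opposite angle. By the half-angle formulas, the result is
\begin{equation}\label{eq:int}
\int_\beta^{\pi-\beta'}\frac{dt}{b\sin t}=\frac1b\ln\Big(\cot\frac\beta2\cot\frac{\beta'}2\Big)=\frac1b\ln\frac{H+b}{H-b}.
\end{equation}
Put
$$
\sigma(H)=\frac1d\ln\frac{H+d}{H-d}=\frac2H+O(H^{-3}),\qquad c=\int_0^{\pi/2}\frac{d\phi}{w}=\sigma(\ell_0+\ell_1).
$$
If $[\phi_{n+1},\phi_n]$ contains no multiple of $\pi/2$, then $q_nq_{n+1}$ is a diagonal, and its width equals $w$ on this interval. So (\ref{eq:int}) gives the exact formula
\begin{equation}\label{eq:free}
s_{n+1}-s_n=\sigma(H_n).
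\end{equation}
If the same is true of the next interval, then $q_{n+2}=q_n$ and $H_{n+1}=H_n$.

Let $\phi_*$ be a multiple of $\pi/2$. We say that a distant point $x_{n-1}$ has {\it coordinates $(y,J)$ before $\phi_*$} if
$$
J=\frac c{\sigma(H_{n-1})},\qquad s(\phi_*)-s_n=\Big(\frac12+y\Big)\sigma(H_{n-1}),\qquad|y|<\frac12.
$$
By (\ref{eq:free}), these data determine $\phi_{n-1}$ and $\phi_n$. So they are continuous coordinates on an open set of points, up to the central symmetry of the rectangle, which commutes with $F$.

\begin{lemma}\label{lm:ret}
Let $\ell$ be the length of the sides of direction $\phi_*$, and let $\kappa=c\ell$. Fix $\tau>0$. For $|y|\le1/2-\tau$ and large $J$, there are continuous functions
$$
J'=J-\Big(\kappa-\frac{\kappa^2}{4J}\Big)y+O(J^{-2}),\qquad Y=y+J'+O(J^{-2})
$$
with the following property. If $n$ is an integer and $|Y-n|\le1/2-\tau$, then $F^n$ is defined at the point with coordinates $(y,J)$ before $\phi_*$, and its image has coordinates $(Y-n,J')$ before $\phi_*-\pi/2$.
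\end{lemma}

\proof
Assume that $\phi_*=0$ and that the given point is $x_{-1}$. By (\ref{eq:s}), $\phi_1<0<\phi_0$. Let $\ell'$ be the length of the other sides, and write
$$
\eps=2/H_0,\qquad\phi_0=\ell'\eps t_-,\qquad\phi_1=-\ell'\eps t_+.
$$
The chord $q_0q_1$ is a side, and its width is $\ell'\cos\phi$. So (\ref{eq:int}) gives $t_-+t_+=1+O(\eps^2)$. Since $w=\ell'\cos\phi+\ell|\sin\phi|$, for small $\phi<0$ one has
\begin{equation}\label{eq:phis}
|\phi|/\ell'=s+\ell s^2/2+O(s^3).
\end{equation}
The triangle $q_0z_1q_2$ has base $\ell$ and base angles $\phi_0$ and $|\phi_2|$. By (\ref{eq:H}) and the Sine Rule,
\begin{equation}\label{eq:kick}
H_1-H_0=\ell\,\frac{|\phi_2|-\phi_0}{|\phi_2|+\phi_0}+O(\eps^2).
\end{equation}

We use this formula twice. By (\ref{eq:delta}), $|\phi_2|=\ell'\eps(1+t_+)+O(\eps^2)$, so $H_1=H_0+\ell t_++O(\eps)$. From this and (\ref{eq:phis}),
$$
\sigma(H_1)=\eps(1-\ell\eps t_+/2)+O(\eps^3),\qquad s_1=\eps t_+(1-\ell\eps t_+/2)+O(\eps^3).
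$$
Now $s_2=s_1+\sigma(H_1)$, and (\ref{eq:phis}) gives $|\phi_2|=\ell'\eps(1+t_+)(1+\ell\eps/2)+O(\eps^3)$. Returning to (\ref{eq:kick}), we obtain
$$
\frac{s_1}{\sigma(H_1)}=t_++O(\eps^2),\qquad H_1-H_0=\ell t_++\frac{\ell^2\eps}4(1-t_+^2)+O(\eps^2).
$$
Reflection in the horizontal axis of the rectangle reverses the orbits. So the same formulas hold with $-s_0,H_{-1},t_-$ in place of $s_1,H_1,t_+$. Consequently $t_\pm=1/2\mp y+O(\eps^2)$, and
$$
H_1-H_{-1}=-2\ell y\,(1-\ell\eps/4)+O(\eps^2).
$$

Define $J'=c/\sigma(H_1)$ and $Y=J'+1/2-s_1/\sigma(H_1)$. The stated expansions follow, because $\eps=c/J+O(J^{-2})$ and the derivative of $c/\sigma(H)$ is $c/2+O(H^{-2})$.

It remains to follow the orbit. If $s_1\le s_i\le c-(1+\tau)\sigma(H_1)$ and $H_i=H_1+O(1)$, then $s_{i+1}<c$ by (\ref{eq:s}), so (\ref{eq:free}) applies. By induction, $H_i=H_1$ for $1\le i<n$ and $s_i=s_1+(i-1)\sigma(H_1)$ for $1\le i\le n$. None of the lines $L_0,\dots,L_n$ is parallel to a side, and $c-s_n=(1/2+Y-n)\sigma(H_1)$.
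\proofend

Read the indices of $\ell_k$ modulo 2, and put
$$
\kappa_k=c\ell_k,\qquad\lambda_k=2-\kappa_k,\qquad p=\lambda_0\lambda_1.
$$
The limiting map of Lemma \ref{lm:ret} is
$$
J_k=J_{k-1}-\kappa_ky_k,\qquad y_{k+1}=y_k+J_k-n_k.
$$
Eliminating $J_k$, we get
\begin{equation}\label{eq:rec}
\lambda_ky_k-y_{k-1}-y_{k+1}=m_k,\qquad\text{where }m_k=n_k-n_{k-1}.
\end{equation}

\begin{lemma}\label{lm:mode}
For every rectangle, (\ref{eq:rec}) has a solution of even period $M$ with all $|y_k|<1/2$ and with integers $m_k$ whose sum $g$ over a period is positive.
\end{lemma}

\proof
Let $\kappa_*=\sqrt2\ln(1+\sqrt2)=1.246\ldots$ be the value of $\kappa_k$ for the square. Since $w\ge\ell_0(\cos\phi+\sin\phi)$ on $[0,\pi/2]$, one has $\kappa_0\le\kappa_*$. Also
$$
\kappa_0+\kappa_1=\frac1u\ln\frac{1+u}{1-u},\qquad u=\frac d{\ell_0+\ell_1}\ge\frac1{\sqrt2},
$$
and this function increases with $u$. So $\kappa_0+\kappa_1\ge2\kappa_*$, and therefore
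$$
3/4<\lambda_0<2,\qquad\lambda_1\le\lambda_0,\qquad p\le(2-\kappa_*)^2<2-\sqrt2.
$$
In each of the following cases $y_{-k}=y_k$, the unlisted $m_k$ in a period vanish, and (\ref{eq:rec}) is checked by substitution.

(a) Let $p<0$. Take $M=2$, $m_1=1$, and $(y_0,y_1)=-(2,\lambda_0)/(4-p)$. Then $|y_1|<|y_0|<1/2$.

(b) Let $p\ge0$ and $\lambda_0(3-p)\ge2$. Take $M=8$, $m_0=1$, and
$$
(y_0,\dots,y_4)=\frac{\big(2-4p+p^2,\ -\lambda_0(3-p),\ p-2,\ \lambda_0,\ 2\big)}{\lambda_0(2-p)(4-p)}.
$$
The largest modulus is $|y_1|$. It is less than $1/2$ because $p^2-4p+2>0$.

(c) Let $p\ge0$ and $\lambda_0(3-p)<2$. Then $p>0$ and $0<\lambda_1\le\lambda_0<1$. Take $M=6$, $m_0=m_3=1$, and
$$
(y_0,\dots,y_3)=\frac{\big(2-\lambda_1(3-p),\ \lambda_0+p-2,\ \lambda_1+p-2,\ 2-\lambda_0(3-p)\big)}{(1-p)(4-p)}.
$$
Here $0<y_3\le y_0$. The inequality $y_0<1/2$ is equivalent to $\lambda_0(5-p)<6-2p$, which holds since $\lambda_0<1$ and $p<1$. Finally, $y_1=(\lambda_0y_0-1)/2$ and $y_2=(\lambda_1y_3-1)/2$ lie in $(-1/2,0)$.
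\proofend

\paragraph{Proof of Theorem \ref{thm:rect}.}
Fix the solution of Lemma \ref{lm:mode} and a large integer $N$. Consider points with coordinates $(y,J)$ before the direction of the short sides such that $Z=(y,J-N)$ lies in a small fixed disc about $(y_0,y_0-y_{-1})$. Lemma \ref{lm:ret} applies $M$ times in succession, with $n_k=N+m_0+\dots+m_k$. It sends $Z$ continuously to a new point $Z'$, measured with $N+g$ in place of $N$.

Up to $O(N^{-2})$, the map $Z\mapsto Z'$ is the affine map obtained from the limiting one by replacing $\kappa_k$ with $\tilde\kappa_k=\kappa_k-\kappa_k^2/(4N)$. Put $\tilde\lambda_k=2-\tilde\kappa_k$ and $p_N=\tilde\lambda_0\tilde\lambda_1$. The chosen formula of Lemma \ref{lm:mode}, evaluated at $\tilde\lambda_k$, gives a fixed point $Z_N$ of this affine map, and $Z_{N+g}-Z_N=O(N^{-2})$. So, for some fixed $\varrho>0$, the deviation $\zeta=Z-Z_N$ is transformed on the disc $|\zeta|\le\varrho$ by a continuous map
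\begin{equation}\label{eq:zeta}
\zeta'=U_N^{M/2}\zeta+O(N^{-2}),\qquad
U_N=\begin{pmatrix}1-\tilde\kappa_1&1\\-\tilde\kappa_1&1\end{pmatrix}\begin{pmatrix}1-\tilde\kappa_0&1\\-\tilde\kappa_0&1\end{pmatrix}.
\end{equation}
One has $\det U_N=1$ and ${\rm tr}\,U_N=p_N-2$. The quadratic form $Q_N(\zeta)=\det(U_N\zeta,\zeta)$ is invariant under $U_N$. Its determinant is $p_N(4-p_N)/4$, and $Q_N(0,1)=\tilde\lambda_1$.

We look for points that stay in the disc $|\zeta|\le\varrho$ under the successive maps (\ref{eq:zeta}) with indices $N,N+g,N+2g,\dots$

{\it Case $p>0$.} This is the case $\ell_1/\ell_0<t_*$. The norms $\|\zeta\|_N=Q_N(\zeta)^{1/2}$ are uniformly equivalent to the Euclidean one, and $Q_{N+g}-Q_N=O(N^{-2})$. Hence
$$
\|\zeta'\|_{N+g}\le(1+O(N^{-2}))\|\zeta\|_N+O(N^{-2}).
$$
The errors are summable. So, for large $N$, all points of a smaller concentric disc stay forever.

{\it Case $p<0$.} The limit of $U_N^{M/2}$ is hyperbolic. Take a small square centered at zero in the coordinates given by its eigenvectors. For large $N$, every arc in the square that joins the two sides transverse to the expanding direction contains a subarc whose image is again such an arc. The resulting nested arcs have a common point, and it stays forever.

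{\it Case $p=0$.} Now $\kappa_1=2$ and $\tilde\lambda_1=1/N$. So $Q_N$ is positive definite, with determinant of order $1/N$. Hence the norm $\|\zeta\|_N=(NQ_N(\zeta))^{1/2}$ is at least a fixed multiple of $|\zeta|$. Write $Q_N=Q^{(0)}+Q^{(1)}/N+Q^{(2)}/N^2$, where $Q^{(0)}\ge0$. Then $NQ_N-(N+g)Q_{N+g}=-gQ^{(0)}+O(N^{-2})$. By Brouwer's theorem, every sufficiently small $\zeta'$ has a preimage $\zeta$ in the disc under (\ref{eq:zeta}), and
$$
\|\zeta\|_N\le(1+O(N^{-2}))\|\zeta'\|_{N+g}+O(N^{-3/2}).
$$
These errors are summable too. Start with $\zeta=0$ at index $N+ig$ and take preimages down to index $N$. They all have size $O(N^{-1/2})$, uniformly in $i$. A limit point of the last preimages, as $i\to\infty$, stays forever.

For a point that stays forever, $J_k=gk/M+O(1)$. The first $k$ passages take $n\sim gk^2/(2M)$ steps, and $|x_n|\sim J_k/c$. Hence $|x_n|\sim c^{-1}\sqrt{2gn/M}$. The square has $p>0$ and falls under case (c) of Lemma \ref{lm:mode}, so $g/M=1/3$ and $c=\kappa_*/\ell$.
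\proofend

\section{Escaping orbits for generic ovals}\label{sect:gen}

Let ${\cal O}$ be the set of functions $h\in C^2(S^1)$ with $h>0$ and $h+h''>0$, equipped with the $C^2$ topology. These are the $C^2$ ovals of positive curvature.

\begin{theorem}\label{thm:gen}
For a residual set of $h\in{\cal O}$, the map $F$ has no invariant simple closed curve surrounding the table, and it has an orbit with $|F^n(x)|\to\infty$. The same holds within the centrally symmetric ovals. Both statements also hold for the outer area billiard.
\end{theorem}

As in \cite{So}, we first remove all invariant curves by a Baire argument and then construct an orbit in the resulting region of instability, in the spirit of Mather \cite{Ma2}. The implementation of both steps is different.

We use Birkhoff's theorem in the following form, see \cite[Chapter I]{He} and \cite{Ma1}. Consider an area preserving $C^1$ twist diffeomorphism of an open cylinder that fixes both ends, the lower end having finite area. {\it Every invariant non-contractible simple closed curve is a Lipschitz graph. Moreover, an invariant Lipschitz graph exists whenever some invariant open set contains a neighborhood of the lower end and misses a neighborhood of the upper end.}

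\subsection{Absence of invariant curves}

We shall lower $h''$ on many very short intervals. Herman \cite{He} used perturbations of this kind near an integrable map. To apply them to an arbitrary oval, we use the degeneracy of the second variation at almost every point of an invariant curve, which is related to Arnaud's work on Green bundles \cite{Ar}.

\begin{lemma}\label{lm:nocurve}
For a residual set of $h\in{\cal O}$, there are no invariant Lipschitz graphs. The same holds within the $\pi$-periodic functions $h$.
\end{lemma}

\proof
Let ${\cal Z}_j$ be the set of $h\in{\cal O}$ for which there is a Lipschitz lift $f$ of a circle homeomorphism such that
$$
1/j\le f(\theta)-\theta\le\pi-1/j,\qquad 1/j\le f'\le j\ \text{ a.e.},
$$
and every sequence $\theta_n=f^n(\theta)$, $n\in\mathbb Z$, solves (\ref{eq:EL}). An oval with an invariant Lipschitz graph lies in some ${\cal Z}_j$. Equation (\ref{eq:EL}) involves only $h$ and $h'$, so ${\cal Z}_j$ is closed by the Arzel\`a--Ascoli theorem. We show that its interior is empty.

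For $h\in{\cal Z}_j$ and a finitely supported sequence $\xi$, consider the second variation
$$
Q_\theta(\xi)=\sum_n\big(S_{11}\xi_n^2+2S_{12}\xi_n\xi_{n+1}+S_{22}\xi_{n+1}^2\big),
$$
where the derivatives in the $n$th term are taken at $(\theta_n,\theta_{n+1})$. For almost every $\theta$, all the derivatives $u_n=(f^n)'(\theta)$ exist, are positive, and solve the linearization of (\ref{eq:EL}). Writing $\xi_n=u_n\chi_n$ and summing by parts, we get
$$
Q_\theta(\xi)=\sum_n|S_{12}|\,u_nu_{n+1}(\chi_{n+1}-\chi_n)^2.
$$
So, by continuity, $Q_\theta\ge0$ for all $\theta$.

Since $\int_0^{2\pi}u_n\,d\theta=2\pi$, Fatou's lemma shows that, for almost every $\theta$, the sequence $u_n$ has bounded subsequences both as $n\to+\infty$ and as $n\to-\infty$. Also $u_{n+1}\le ju_n$. Let $\chi$ descend from $\chi_0=1$ to zero on each side in $N$ equal jumps, placed at indices of these subsequences. Then $Q_\theta(\xi)=O(1/N)$. Thus
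\begin{equation}\label{eq:cap}
\inf\{Q_\theta(\xi):\xi_0=1\}=0\quad\text{for almost every }\theta.
\end{equation}

Suppose that ${\cal Z}_j$ contains a ball about $h$. Fix a small $\eps>0$. For even $k$, choose a smooth $2\pi/k$-periodic function $g_k$ of mean zero with
$$
g_k''(0)=-\eps,\qquad-\eps\le g_k''\le\eps/k.
$$
Then $g_k\to0$ in $C^1$, and $h+g_k\in{\cal Z}_j$ for large $k$. Along a subsequence, the corresponding maps $f_k$ converge uniformly to a map $f$ that serves for $h$.

Given $\theta$, choose multiples $\theta^k$ of $2\pi/k$ that tend to $\theta$. The second derivative of the support function enters the second variation only through the terms
$$
h''(\theta_n)\big(\cot(\delta_{n-1}/2)+\cot(\delta_n/2)\big)\,\xi_n^2.
$$
The second variation for $h+g_k$ along the orbit of $\theta^k$ is nonnegative. In it, $g_k''$ equals $-\eps$ for $n=0$ and is at most $\eps/k$ for the other $n$. Letting $k\to\infty$ with $\xi$ fixed, we find
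$$
Q_\theta(\xi)\ge2\eps\tan(1/2j)\,\xi_0^2\quad\text{for all }\theta\text{ and }\xi.
$$
This contradicts (\ref{eq:cap}). The functions $g_k$ are $\pi$-periodic, so the symmetric case is covered as well.
\proofend

\subsection{Construction of an escaping orbit}

Solve (\ref{eq:EL}) in the form $\theta_{n+1}=G(\theta_{n-1},\theta_n)$. Since $S_{12}<0$, the function $G$ decreases in its first argument. Call a sequence $(\theta_n)_{n\ge0}$ with increments in $(0,\pi)$ an {\it upper chain} if $\theta_{n+1}\le G(\theta_{n-1},\theta_n)$ for all $n\ge1$, and a {\it lower chain} if the opposite inequalities hold. We refer to the numbers $\pi-(\theta_{n+1}-\theta_n)$ as its angles.

The upper chain inequality holds at $n$ whenever some orbit passes through $\theta_n$ and lies on or above the sequence at $n\pm1$. In particular, the minimum of two orbits is an upper chain. Likewise, their maximum is a lower chain. The next lemma goes back to Hall \cite{Ha} and Angenent \cite{An}.

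\begin{lemma}\label{lm:sand}
If a lower chain $\underline\theta$ and an upper chain $\bar\theta$ satisfy $\underline\theta\le\bar\theta$, then a forward orbit lies between them.
\end{lemma}

\proof
Consider the orbits whose initial pairs lie on the segment from $I_1^-=(\underline\theta_0,\underline\theta_1)$ to $I_1^+=(\bar\theta_0,\bar\theta_1)$, and call this segment $I_1$. Suppose that on a closed subsegment $I_n$ one has $\underline\theta_i\le\theta_i\le\bar\theta_i$ for $i\le n$, and that $\theta_n$ takes the values $\underline\theta_n$ and $\bar\theta_n$ at its ends. By the monotonicity of $G$, at these ends $\theta_{n+1}\le\underline\theta_{n+1}$ and $\theta_{n+1}\ge\bar\theta_{n+1}$, respectively. So $I_n$ contains a subsegment $I_{n+1}$ with the same properties. Take a common point of all the $I_n$.
\proofend

We need two more facts. First, by (\ref{eq:step}), (\ref{eq:delta}) and the divergence of the harmonic series, for every $R$ there is $N(R)$ such that
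\begin{equation}\label{eq:turn}
|x_0|\le R\quad\Longrightarrow\quad\delta_0+\dots+\delta_{N(R)-1}>4\pi.
\end{equation}
Second, for every odd $k\ge3$ there is a $k$-periodic orbit whose angles add up to $\pi$ over a period. Indeed, minimize $\sum_{n=0}^{k-1}S(\theta_n,\theta_{n+1})$ over the periodic configurations with $\delta_n>0$ and $\sum\delta_n=\pi$. The minimum is attained because $S$ is positive and tends to infinity as $\delta\to0$.

\begin{lemma}\label{lm:chain}
If there are no invariant Lipschitz graphs, then there is an upper chain whose angles satisfy $\bar\delta_n\to0$ and $\sum\bar\delta_n=\infty$.
\end{lemma}

\proof
Let $j>2D$ be an integer, and let $V$ be the set of exterior points with $|x|<j$. Suppose that $U=\bigcup_{n\ge0}F^n(V)$ is bounded. Then it has finite invariant area and $F(U)\subset U$, so $F(U)$ is dense in $U$. The interior of the closure of $U$ is then invariant, contrary to Birkhoff's theorem. So $U$ is unbounded. Discard the part of an orbit up to its last visit to $V$. We obtain finite orbits that start in the disc of radius $j+3D$, stay in $|x|\ge j$, and end arbitrarily far away.

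Let $N_j=N(j+3D)$. For each $j$, choose such an orbit, ending so far away that it has more than $N_j+N_{j+1}+2$ steps and its last $N_{j+1}$ angles add up to less than $\pi$. This is possible by (\ref{eq:step}).

We glue consecutive orbits. Put $N=N_{j+1}$. Let $\theta_0,\dots,\theta_N$ be the end of the $j$th orbit and $\psi_0,\dots,\psi_N$ the beginning of the next one, shifted by a multiple of $2\pi$ so that $0\le\psi_0-\theta_0<2\pi$. By (\ref{eq:turn}), $\psi_N<\theta_N$. Follow $\theta_i$ for $i\le0$, then $\min(\theta_i,\psi_i)$ for $0\le i\le N$, and then $\psi_i$. Doing this for all $j$ produces an upper chain. Its angles from the $j$th orbit onward are $O(1/j)$, and those in each overlap add up to more than $2\pi$.
\proofend

\paragraph{Proof of Theorem \ref{thm:gen}.}
Take $h$ as in Lemma \ref{lm:nocurve} and $\bar\theta$ as in Lemma \ref{lm:chain}. By Birkhoff's theorem, no invariant simple closed curve surrounds the table. Since $\bar\delta_n\to0$, some lift $\theta^*$ of a periodic orbit lies below $\bar\theta$.

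The set of forward orbits between $\theta^*$ and $\bar\theta$ is nonempty, and we claim that it is compact in the product topology. The initial pairs are bounded, so we only need to exclude that $\theta_1-\theta_0$ tends to $0$ or $\pi$ along a sequence of such orbits. Since $F$ fixes the ends of the cylinder, every increment would then have the same limit. A limiting sequence would be constant or equal to $\theta_0+n\pi$. The former cannot lie above $\theta^*$. The latter cannot lie below $\bar\theta$, because $\sum\bar\delta_n=\infty$.

Let $\theta$ be an orbit in this set that maximizes $\sum2^{-n}\theta_n$. Suppose that it visits a disc of radius $R$ infinitely often, and let $N=N(R)$. Take one of the periodic orbits found above, of period at least $N$. Choose a time $n$ with $|x_n|\le R$, so late that all $\bar\delta_i$ with $i\ge n$ are smaller than the least angle of this periodic orbit. Lift the periodic orbit to a sequence $\psi$ with $\theta_n-2\pi<\psi_n\le\theta_n$.

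Then $\psi_i\le\bar\theta_i$ for $i\ge n$, and $\psi_{n+N}>\theta_{n+N}$ by (\ref{eq:turn}). The sequence equal to $\theta_i$ for $i\le n$ and to $\max(\theta_i,\psi_i)$ for $i\ge n$ is a lower chain lying below $\bar\theta$. Lemma \ref{lm:sand} gives an orbit between these two chains, contradicting the maximality of $\theta$. Therefore $|x_n|\to\infty$.

Finally, consider the outer area billiard, whose reflection law is $B_{n-1}=A_n$. Let $S$ be the area enclosed by the two tangent segments and the table. Then
$$
S_1=-A^2/2,\qquad S_2=B^2/2,\qquad S_{12}=-AB/\sin\delta<0.
$$
The law is again (\ref{eq:EL}), and it involves only $h$ and $h'$. The map is an area preserving $C^1$ twist diffeomorphism in the coordinates $(\theta,A^2/2)$. The function $h''$ enters the second variation only through the terms $h''(\theta_n)(B_{n-1}+A_n)\xi_n^2$, whose coefficients have a positive lower bound on compact parts of the cylinder. The function $S$ is positive and tends to infinity as $\delta\to0$. Estimate (\ref{eq:step}) is immediate, and $\delta$ is still comparable with $1/|x|$. Only these properties were used in this section, so the proof applies to this map as well.
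\proofend

\end{document}
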